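\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\ff}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cl}[1]{\langle #1\rangle}

\title[Zero-cycles on algebraic tori]{Zero-cycles on algebraic tori over $p$-adic fields and number fields}
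\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be a torus over a $p$-adic field or a number field. We show that the Chow group of zero-cycles of degree zero on a smooth compactification of $T$ is isomorphic to the group of $R$-equivalence classes of $T$. This answers a question of Merkurjev for these fields, with no restriction on the dimension or on the ramification.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the Chow group of zero-cycles on a smooth compactification of an algebraic torus.

Let $T$ be a torus over a field $k$. In the 1970s Colliot-Th\'el\`ene and Sansuc \cite{CTS77} identified the group $T(k)/R$ of $R$-equivalence classes with $H^1(k,S)$ for an explicit torus $S$. Let $X$ be a smooth projective compactification of $T$, and let $A_0(X)\subset\CH_0(X)$ be the subgroup of classes of degree zero. Merkurjev \cite{Me08} asked whether the map
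\begin{equation}\label{phi}
\varphi\colon T(k)/R\to A_0(X),\qquad t\mapsto [t]-[1],
\end{equation}
is a homomorphism, and whether it is an isomorphism. He proved both over any field when $\dim T\le 3$. Kahn \cite{Kah14} studied the question from the motivic point of view.

In higher dimensions much less is known, even about the size of $A_0(X)$. Over a $p$-adic field Colliot-Th\'el\`ene \cite{CT05} proved, for all connected linear groups, that $A_0(X)$ is finite up to its $p$-primary part. The general finiteness theorem of Saito and Sato \cite{SS10} also leaves this part aside. Over a number field Liang \cite{Li13} described the image of $A_0(X)$ in the sum of the local groups, but this gives no information on the kernel.

We prove that \emph{$\varphi$ is an isomorphism of groups for every torus over a $p$-adic field or a number field} (Theorems~\ref{local} and~\ref{global}). In particular, $A_0(X)$ is finite and can be computed from the character lattice (Corollary~\ref{conseq}). Some hypothesis on the field is necessary (Remark~\ref{example}).

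The problem is to compare the norm of a point with the corestriction of the corresponding cycle. We expand their difference in $\gamma$-operations on the ring of zero-cycles and calculate modulo corestrictions. The main difficulty is wild ramification. In Section~\ref{sectower} we show that a single curve carries representatives of a given $R$-equivalence class over all layers of a suitable $\Z_p$-extension. It follows that $[t]-[1]$ is a corestriction from every layer. In Section~\ref{seclocal} we deduce the wild case from this, and treat the tame case with an explicit curve. In Section~\ref{secglobal} we pass to number fields by moving cycles and enlarging the torus.

Our proofs use flasque resolutions, arithmetic duality, Tate's estimate of the different in a $\Z_p$-extension \cite{Ta67}, and a form of Karpenko's Weil transfer of cycles \cite{Ka00}. Proposition~\ref{curve} is an elementary substitute for the field of norms of Fontaine and Wintenberger \cite{Wi83}. Our use of the $\gamma$-operations is close in spirit to the use of symmetric powers of curves in \cite{Vo95} and \cite{MP10}.

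\section{Preliminaries on algebraic tori}\label{sectori}

Throughout, $k$ has characteristic $0$, and $\Gamma_F$ is the absolute Galois group of a field $F$. A $p$-adic field is a finite extension of $\Q_p$. We write $\hat S$ for the character lattice of a torus $S$. The torus $S$ is \emph{flasque} if $\hat H^{-1}(H,\hat S)=0$ for every subgroup $H$ of the Galois group of a splitting field.

We fix a torus $T$ over $k$ and an exact sequence
$$1\to S\to P\to T\to 1$$
with $S$ flasque and $P$ quasi-trivial. Let $E/k$ be a finite Galois extension splitting $P$. We use the following facts from \cite{CTS77}.

For every extension $F/k$ the boundary map $\partial$ induces an isomorphism $T(F)/R\simeq H^1(F,S)$, which takes norms to corestrictions. Thus the $R$-trivial points are the points coming from $P(F)$. They include the norms from $T(EF)$, and they form an open subgroup if $F$ is $p$-adic. The group $H^1(F,S)$ is killed by $[EF:F]$, and it is zero if $EF/F$ is cyclic.

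By \cite[Theorem~2.2]{CTS87}, a torsor under a flasque torus extends from a dense open subset, or from the generic point, to the whole of a regular integral scheme. For duality theorems we refer to \cite[Chapter~I]{Mil}. In particular, over a $p$-adic field $F$ the finite groups $H^1(F,S)$ and $H^1(F,\hat S)$ are dual.

\begin{lem}\label{dual}
Let $F'/F$ be an extension of $p$-adic fields containing $k$, and let $G=\Gal(EF/F)$.

a) If $F'\cap EF=F$, then the norm map $T(F')/R\to T(F)/R$ is bijective.

b) If $|G|^2$ divides $[F':F]$, then every point of $T(F)$ is $R$-trivial over $F'$.
\end{lem}
\begin{proof}
The map in a) is dual to the restriction $H^1(F,\hat S)\to H^1(F',\hat S)$, and both these groups equal $H^1(G,\hat S)$.

For b) put $F''=F'\cap EF$. Then $|G|$ divides $[F':F'']$, so the composite $T(F'')/R\to T(F')/R\to T(F'')/R$ is trivial. The second map is injective by a).
\end{proof}

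\section{Preliminaries on zero-cycles}\label{seccycles}

Let $X$ be a smooth projective compactification of $T$. For a finite extension $F\subset\bar k$ of $k$ we identify the group of zero-cycles on $T_F$ with the subring
$$Z(F)=\Z[T(\bar k)]^{\Gamma_F}$$
of the group ring. We put $\cl t=[t]-[1]$. For a finite extension $L/F$ and $x\in Z(L)$, we denote by $\cores_{L/F}x$ and $\Nm_{L/F}x$ the sum and the product of the conjugates $\sigma x$, $\sigma\in\Gamma_F/\Gamma_L$. The norm of a point $t\in T(L)$ is written $N_{L/F}t$.

We write $x\equiv y$ if $x,y\in Z(F)$ have the same class in $\CH_0(X_F)$. Since $X$ is smooth, every class comes from $Z(F)$. Hence $A(F):=A_0(X_F)$ is generated by the elements $\cores_{L/F}\cl t$. This group is killed by $[EF:F]$, because $X_E$ is rational.

Let $\OO$ be the semilocal ring of $\Spec k[u]$ at the points $0$ and $1$, and let $\bar\OO$ be its integral closure in $\overline{k(u)}\supset\bar k$. A \emph{family} over $F$ is an element of $\Z[T(\bar\OO)]$ invariant under $\Gamma_{F(u)}$.

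Let $B$ be a reduced finite flat algebra over $\OO\otimes F$, and let $t\in T(B)$. The sum of the images of $t$ under all algebra homomorphisms $B\to\bar\OO$ is a family, and such sums generate the group of families. Any $\bar k$-homomorphism $\bar\OO\to\bar k$ with $u\mapsto i$ takes this sum to the push-forward under $t$ of the fiber of $\Spec B$ over $u=i$. Therefore every family $\Phi$ has well-defined ends $\Phi(0),\Phi(1)\in Z(F)$, and $\Phi(0)\equiv\Phi(1)$.

The differences $\Phi(0)-\Phi(1)$ form a subgroup $W(F)\subset Z(F)$, and $\cores_{L/F}W(L)\subset W(F)$. Since $P$ is open in an affine space, $[t]-[t']\in W(F)$ whenever $t$ and $t'$ are $R$-equivalent.

\begin{lem}\label{torsor}
Let $C$ be a smooth curve over $F$, and let $\eta\in H^1(C,S)$. Let $f\colon C\to\PP^1$ be finite over a neighborhood of two rational points $a\ne b$, and write $f^*(a-b)=\sum n_c\,c$. For each $c$ above $a$ or $b$ choose $t_c\in T(F(c))$ with $\partial t_c=\eta(c)$. Then $\sum n_c\cores_{F(c)/F}[t_c]\in W(F)$.
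\end{lem}
\begin{proof}
We may assume that $a=0$ and $b=1$. Let $B$ be the semilocal ring of $C$ at the points $c$. As $H^1(B,P)=0$, we have $\eta_B=\partial t$ for some $t\in T(B)$. The point $t$ defines a family, and $t(c)$ is $R$-equivalent to $t_c$.
\end{proof}

\begin{prop}\label{families}
If $x\equiv y$, then $x$ and $y$ are the ends of a family.
\end{prop}
\begin{proof}
Extend the torsor $P\to T$ to a class $\xi\in H^1(X,S)$. For each closed point $c$ of $X_F$ choose $t_c\in T(F(c))$ with $\partial t_c=\xi(c)$, taking $t_c=c$ if $c\in T_F$. The rule $c\mapsto\cores_{F(c)/F}[t_c]$ is a retraction of the group of zero-cycles on $X_F$ onto $Z(F)$. By Lemma~\ref{torsor} it takes the divisor of a function on a curve into $W(F)$. Thus $x-y\in W(F)$, and it remains to add a constant family.
\end{proof}

For an abelian group $M$ we define maps $\gamma^j\colon\Z[M]\to\Z[M]$ by
$$\sum_{j\ge 0}\gamma^j\Big(\sum_a n_a[a]\Big)w^j=\prod_a(1+\cl a w)^{n_a}.$$

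\begin{cor}\label{operations}
The product, the maps $\Nm_{L/F}$ and $\gamma^j$, and the push-forward along a homomorphism of tori respect the relation $\equiv$. The rule $\sum n_a[a]\mapsto\prod a^{n_a}$ induces a homomorphism $\rho\colon\CH_0(X_F)\to T(F)/R$.
\end{cor}
\begin{proof}
The same formulae define these operations on families, and they commute with taking ends. The last rule takes a family to a point of $T(\OO\otimes F)$, whose values at $0$ and $1$ are $R$-equivalent.
\end{proof}

If $L/F$ is Galois and $t\in T(L)$, then
\begin{equation}\label{expand}
\begin{aligned}
\gamma^j(\cores_{L/F}\cl t)&=\sum_{J\subset\Gal(L/F),\ |J|=j}\ \prod_{\sigma\in J}\cl{\sigma t},\\
\cl{N_{L/F}t}&=\sum_{j\ge1}\gamma^j(\cores_{L/F}\cl t).
\end{aligned}
\end{equation}

For an \'etale $F$-algebra $L$ and $t\in T(L)$ we put
$$\delta_{L/F}(t)=\cl{N_{L/F}t}-\cores_{L/F}\cl t\in A(F).$$
This element depends only on the $R$-equivalence class of $t$, and it is compatible with extension of the base field. We have $\delta_{F\times F/F}(s,t)=\cl s\cl t$. For a tower $L'/L/F$ and $t\in T(L')$ we have
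\begin{equation}\label{trans}
\delta_{L'/F}(t)=\delta_{L/F}(N_{L'/L}t)+\cores_{L/F}\delta_{L'/L}(t).
\end{equation}

\begin{lem}\label{criterion}
If $\delta_{L/k}=0$ for every \'etale $k$-algebra $L$, then $\varphi$ is an isomorphism of groups.
\end{lem}
\begin{proof}
The case $L=k\times k$ shows that $\varphi$ is a homomorphism. The case of fields shows that it is surjective. It is injective because $\rho\circ\varphi$ is the identity.
\end{proof}

\section{Rational points over $\Z_p$-extensions}\label{sectower}

In this section the base field is a $p$-adic field $F$, and $G=\Gal(E/F)$ is a $p$-group. Let $F_\infty/F$ be a $\Z_p$-extension with layers $F_n$ of degree $p^n$. We call it \emph{admissible} if $F_1$ is not contained in the unramified extension of degree $p$ of $E$. In this case $E_n=E\otimes_FF_n$ is a field, $\Gal(E_n/F_n)=G$, and the extensions $E_n/E$ and $F_n/F$ are totally ramified.

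We fix an admissible extension. The following lemma is due to Tate \cite[\S3]{Ta67}.

\begin{lem}\label{different}
There is an integer $b$ such that, for every $n$, the different of $E_n/F_n$ has valuation at most $b$ for the normalized valuation of $E_n$.
\end{lem}
\begin{proof}
In terms of the upper ramification groups, the valuation of this different, normalized on $F$, equals
$$\int_{-1}^\infty\big(|\Gal(F_n/F)^u|^{-1}-|\Gal(E_n/F)^u|^{-1}\big)\,du.$$
Choose $u_0$ with $G^{u_0}=1$. The integrand vanishes for $u\ge u_0$. For $u\le u_0$ it is $O(p^{-n})$, because $\Gal(F_\infty/F)^{u_0}$ is open by local class field theory. The ramification index of $E_n/F$ is at most $|G|p^n$.
\end{proof}

\begin{prop}\label{curve}
Let $t\in T(F)$. There exist a closed subscheme $C\subset T$ of dimension at most $1$ and points $t_n\in C(F_n)$, $n\ge0$, such that $N_{F_n/F}t_n$ is $R$-equivalent to $t$.
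\end{prop}
\begin{proof}
Let $v$ be the normalized valuation of $E_n$. The valuation of a vector means the least valuation of its coordinates. Put $\mathcal E=R_{E/F}\A^1$, so that $\mathcal E(F_n)=E_n$.

\emph{Step 1: uniformizers on a curve.} Let $E^0/F$ be the maximal unramified subextension of $E/F$, and let $\pi_n$ be a uniformizer of $F_n$. A uniformizer $\varpi$ of $E_n$ is a root of an Eisenstein polynomial of degree $[E:E^0]$ over $E^0F_n$. The derivative of this polynomial at $\varpi$ has valuation at most $b$.

Expand the coefficients in powers of $\pi_n$ with Teichm\"uller digits from $E^0$, and discard the terms of degree greater than $2b+1$. We obtain an Eisenstein polynomial $h(\pi_n,y)$, where $h\in E^0[u,y]$ is monic in $y$ and belongs to a finite set independent of $n$. By Hensel's lemma $h(\pi_n,y)$ has a root $\varpi_n\in E_n$, which is again a uniformizer. The equation $h(u,y)=0$ defines a subscheme of $\A^1\times\mathcal E$ finite over $\A^1$. Hence all the points $\varpi_n\in\mathcal E^\times(F_n)$ lie on one closed subscheme of dimension at most $1$.

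\emph{Step 2: approximate points on a curve.} Identify $T_E$ with $\Gm^d$. An element $g\in G$ acts on $T(E_n)=(E_n^\times)^d$ by $y\mapsto g(y)^{A_g}$, where the exponent denotes the monomial map given by a matrix $A_g\in\mathrm{GL}_d(\Z)$. It acts on the Lie algebra $E_n^d$ by $x\mapsto A_g\,g(x)$.

By Lemma~\ref{dual}a there is $s_n\in T(F_n)$ whose norm is $R$-equivalent to $t$. The valuations of its coordinates form an element of $(\Z^d)^G$. The norms from $T(E_n)$ are $R$-trivial and realize all elements of $|G|(\Z^d)^G$. We may therefore assume that the valuations of the coordinates of $s_n$ are bounded independently of $n$.

Truncating $\varpi_n$-adic expansions, we obtain $a_n\in(E_n^\times)^d$ with
$$s_n/a_n=1+\varepsilon_n,\qquad v(\varepsilon_n)>3b.$$
The inverse different of $E_n/F_n$ contains an element of trace $1$. Truncating it, we obtain $\theta_n\in E_n$ such that $v(\theta_n)\ge-b$ and $\tr\theta_n$ is a unit. The element $\theta_n$ and the coordinates of $a_n$ are values at $\varpi_n$ of Laurent polynomials over $E$, taken from a finite set independent of $n$. By Step~1, the points $(\theta_n,a_n)$ lie on a closed subscheme $C'\subset\mathcal E\times(\mathcal E^\times)^d$ of dimension at most $1$.

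\emph{Step 3: exact points.} Consider the $F$-morphism
$$f\colon C'\times T\to\operatorname{Lie}T,\qquad f(\theta,a,y)=\sum_{g\in G}A_g\,g\big(\theta\cdot(y/a-1)\big).$$
For $y\in T(F_n)$ we have $g(y)=y^{A_g^{-1}}$. So, over $E_n$ and in the coordinates $y=s_n(1+x)$, the morphism $f_n=f(\theta_n,a_n,-)$ is given by
\begin{align*}
f_n&=\sum_{g\in G}g(\theta_n)A_g\Big((1+g\varepsilon_n)(1+x)^{A_g^{-1}}-1\Big)\\
&=\tr(\theta_n)\,x+r(x)+r'(x).
\end{align*}
Here $r'$ collects the terms containing $\varepsilon_n$. It is a power series whose coefficients have valuation greater than $2b$. The series $r$ has order at least $2$, and its coefficients have valuation at least $-b$.

Thus $r+r'$ is a contraction of the ball $v(x)>2b$. It follows that $f_n$ has exactly one zero $t_n$ in this ball, and that $f_n$ is \'etale at $t_n$. The ball is $G$-stable and $f_n$ is defined over $F_n$, so $t_n\in T(F_n)$. The subscheme $f=0$ of $C'\times T$ is \'etale over $C'$ at all the points $(\theta_n,a_n,t_n)$. Hence the points $t_n$ lie on a closed subscheme of $T$ of dimension at most $1$.

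\emph{Step 4: the point $t_n/s_n$ is $R$-trivial.} Let $1+x\in T(F_n)$ with $v(x)=i>2b$. Then $A_g\,g(x)$ is congruent to $x$ modulo $\varpi_n^{2i}$. Therefore the norm of the point $1+(\theta_n/\tr\theta_n)x\in T(E_n)$ is congruent to $1+x$ modulo $\varpi_n^{2i-2b}$. Since $2i-2b>i$, successive approximation shows that $1+x$ is a norm from $T(E_n)$.
\end{proof}

\begin{prop}\label{norms}
For every $t\in T(F)$ and every $m$, the class of $\cl t$ lies in $\cores_{F_m/F}A(F_m)$.
\end{prop}
\begin{proof}
Take $C$ and $t_n$ as in Proposition~\ref{curve}, and put $z_n=\cores_{F_n/F}\cl{t_n}$. By Mattuck's theorem \cite{Ma55}, the Picard group of a smooth projective curve over $F$ is finite modulo $|G|$. The group $A(F)$ is killed by $|G|$. Hence the cycles $x-\deg(x)[1]$, where $x$ is a zero-cycle on $C$, represent only finitely many classes in $A(F)$.

So there is an index $n_0$ such that $z_n\equiv z_{n_0}$ for infinitely many $n$. Choose such an $n\ge n_0+m$. By Corollary~\ref{operations} and \eqref{expand},
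$$\gamma^j(z_n)\equiv\gamma^j(z_{n_0})=0\qquad\text{for }j>p^{n_0}.$$
Consequently,
$$\cl t\equiv\cl{N_{F_n/F}t_n}\equiv\sum_{1\le|J|\le p^{n_0}}\ \prod_{\sigma\in J}\cl{\sigma t_n},$$
where $J$ runs over subsets of the cyclic group $\Gal(F_n/F)$. The stabilizer of $J$ under translations has order at most $p^{n_0}$, so its fixed field contains $F_m$. The sum over the orbit of $J$ is the corestriction from this field of a cycle of degree zero.
\end{proof}

\section{Tori over $p$-adic fields}\label{seclocal}

We first assume that the base field is a $p$-adic field $F$ and that $G=\Gal(E/F)$ is an $\ell$-group for some prime $\ell$. Then $A(F)$ is $\ell$-primary. To prove an equality in $A(F)$ we may thus replace $F$ by an unramified extension of degree prime to $\ell$. We call this \emph{enlarging} $F$. The cases $\ell=p$ and $\ell\ne p$ need different arguments.

\medskip
{\bf The wild case.}

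Let $\ell=p$, and let $\mu(F)$ be the group of roots of unity of $p$-power order in $F$. The pro-$p$ completion of $F^\times$ is $\mu(F)\times\Z_p^{[F:\Q_p]+1}$. By class field theory, a cyclic extension of degree $p$ is the first layer of a $\Z_p$-extension if and only if its character vanishes on $\mu(F)$.

Enlarging $F$ increases $[F:\Q_p]$ and does not change the Galois group of a given Galois $p$-extension $M/F$. So after enlarging $F$ there is a $\Z_p$-extension whose first layer is not contained in $M$.

\begin{lem}\label{square}
For every finite extension $F'/F$, the product of any two elements of $A(F')$ is zero.
\end{lem}
\begin{proof}
By the projection formula, and since our hypotheses are stable under finite extensions, it suffices to prove $\cl s\cl t\equiv0$ for $s,t\in T(F)$. After enlarging $F$ we have an admissible $\Z_p$-extension. For large $m$ the point $s$ is $R$-trivial over $F_m$ by Lemma~\ref{dual}b. By Proposition~\ref{norms} we have $\cl t\equiv\cores_{F_m/F}y$ for some $y$. Hence $\cl s\cl t\equiv\cores_{F_m/F}(\cl s y)\equiv0$.
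\end{proof}

\begin{prop}\label{wild}
If $L=F\times F$, or if $L/F$ is cyclic of degree $p$, then $\delta_{L/F}=0$.
\end{prop}
\begin{proof}
The first case is contained in Lemma~\ref{square}. Let $L/F$ be cyclic of degree $p$, and let $t\in T(L)$. In \eqref{expand} the subsets $J$ with $1<|J|<p$ form free orbits. They contribute corestrictions of products, which vanish by Lemma~\ref{square}. Thus
$$\delta_{L/F}(t)\equiv\Nm_{L/F}\cl t.$$

Assume first that $L$ is the first layer of a $\Z_p$-extension, given by a surjection $\chi\colon\Gamma_F\to\Z_p$. Let $M$ be the unramified extension of degree $p$ of $EL$. After enlarging $F$ there is a homomorphism $\psi\colon\Gamma_F\to\Z_p$ which is non-zero modulo $p$ on $\Gamma_M$. One of the characters $\chi/p$ and $\chi/p+\psi$ of $\Gamma_L$ is then non-zero modulo $p$ on $\Gamma_M$. Replacing $\chi$ by $\chi+p\psi$ if necessary, we get a $\Z_p$-extension $F_\infty/F$ such that $F_1=L$ and $F_\infty/L$ is admissible.

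By Proposition~\ref{norms} we have $\cl t\equiv\cores_{F_2/L}y$ with $y\in Z(F_2)$ of degree zero. By Corollary~\ref{operations},
$$\Nm_{L/F}\cl t\equiv\Nm_{L/F}(\cores_{F_2/L}y)=\sum_J\prod_{\sigma\in J}\sigma y,$$
where $J$ runs over the sets of coset representatives of $\Gal(F_2/L)$ in $\Gal(F_2/F)\simeq\Z/p^2$. The latter group acts freely on these sets, because each of its non-trivial subgroups contains $\Gal(F_2/L)$. So the right-hand side is a sum of corestrictions of $p$-fold products of elements of $A(F_2)$. It vanishes by Lemma~\ref{square}.

In the remaining case $\mu(F)\ne1$. Let $\zeta$ be a root of unity of order $p\,|\mu(F)|$. After enlarging $F$, choose the first layer $F'$ of a $\Z_p$-extension so that $F'\not\subset EL(\zeta)$, and put $L'=LF'$. Then $\mu(F')=\mu(F)$, and $N_{F'/F}$ maps this group into $\mu(F)^p$. Hence the character of $L'/F'$ vanishes on $\mu(F')$. The case already treated now applies to each of $F'/F$, $L'/F'$ and $L'/L$.

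By \eqref{trans} we obtain first $\delta_{L'/F}=0$, and then $\delta_{L/F}\circ N_{L'/L}=0$. Since $L'\cap EL=L$, the map $N_{L'/L}$ is surjective on $R$-equivalence classes by Lemma~\ref{dual}a.
\end{proof}

\medskip
{\bf The tame case.}

\begin{prop}\label{tame}
Let $\ell\ne p$. If $L=F\times F$, or if $L/F$ is cyclic of degree $\ell$, then $\delta_{L/F}=0$.
\end{prop}
\begin{proof}
Let $O$ be the ring of integers of $F$, with uniformizer $\pi$ and residue field $\ff$. Enlarging $F$, we assume that $\mu_\ell\subset F$ and $|\ff|\ge\ell+2$. Replacing $E$ by a bigger $\ell$-extension, we assume that $E=F'(\pi^{1/e})$, where $e>1$ is a power of $\ell$ and $F'\supset\mu_e$ is unramified over $F$.

Let $O'$ be the ring of integers of $F'$. Then $O'[x^{\pm1/e}]$ is a Galois extension of $O[x^{\pm1}]$ with group $G$. The $G$-lattice $\hat S$ defines a flasque torus $\mathcal S$ over $O[x^{\pm1}]$. Its pullback to $F[w^{\pm1}]$ under $x=\pi w^e$ is the constant torus $S$.

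\emph{Step 1: a curve.} Put $r=[L:F]$ and $h(y)=\prod_{i=1}^r(y-b_i)$, where the $b_i\in O$ have distinct residues different from $0$ and $1$. Define $g\in O[y]$ of degree $r$ as follows.
\begin{itemize}
\item If $L=F\times F$, then $g=y(y-1)$.
\item If $L/F$ is an unramified field extension, then $g$ is monic with irreducible reduction.
\item If $L=F((c\pi)^{1/\ell})$ with $c\in O^\times$, then $g=c^{-1}h(0)y^\ell$.
\end{itemize}
Let $U\subset\PP^1_O$ be the complement of $gh=0$. The reduced complement of $U$ is \'etale over $O$, and we denote its components by $\Spec O_v$. We pull $\mathcal S$ back to $U$ along the finite map $x=g/h$.

Let $C\subset U_F\times\Gm$ be the smooth curve $g(y)/h(y)=\pi w^e$. It is finite over $\Gm$, and $\mathcal S_C=S_C$. Its fiber over $w=1$ is given by $g=\pi h$ and is isomorphic to $\Spec L$. Its fiber over $w=\pi^{-1}$ is given by $h=\pi^{e-1}g$ and consists of $r$ rational points.

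The points $c_v$ of these two fibers correspond, by reduction, bijectively to the indices $v$. Let $z$ be a local equation of $\Spec O_v$. The field $F(c_v)$ has the same residue field as $O_v$. The valuation of $z$ in $F(c_v)$ is $1$ or $e-1$, so it is prime to $\ell$.

\emph{Step 2: torsors on the curve.} We claim that the image $H$ of
$$H^1(C,S)\to\bigoplus_vH^1(F(c_v),S)$$
has index at most $|H^1(F,S)|$.

Put $K=\ff(y)$, and let $K_v$ be its completion corresponding to $v$. The group $\Gamma_K$ surjects onto $G$, as one sees at a pole of $g/h$. Hence $H^1(K,\hat{\mathcal S})=H^1(G,\hat S)$ has order $|H^1(F,S)|$. By Tate--Nakayama duality, the cokernel of $H^1(K,\mathcal S)\to\bigoplus_vH^1(K_v,\mathcal S)$ has at most this order.

Since $\mathcal S$ is flasque, the torsion group $H^1(U_\ff,\mathcal S)$ surjects onto $H^1(K,\mathcal S)$. Its $\ell$-primary part comes from $H^1(U_\ff,\mathcal A)$, where $\mathcal A=\mathcal S[\ell^\infty]$. By Grothendieck's specialization theorem \cite[XIII, \S2]{SGA1}, the schemes $U_\ff$ and $U$ have the same pro-$\ell$ fundamental group. As $G$ is an $\ell$-group, this gives $H^1(U,\mathcal A)=H^1(U_\ff,\mathcal A)$. So the cokernel of $H^1(U,\mathcal A)\to\bigoplus_vH^1(K_v,\mathcal S)$ has order at most $|H^1(F,S)|$.

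Both $\Spec K_v$ and $c_v$ map to $U$ through $\Spec O_v[[z]][1/z]$. By Abhyankar's lemma and Step~1, their maps to this scheme induce isomorphisms of pro-$\ell$ fundamental groups. Thus $H^1(K_v,\mathcal A)\simeq H^1(F(c_v),\mathcal A)$, compatibly with restriction from $U$. The quotients of these groups by their maximal divisible subgroups are $H^1(K_v,\mathcal S)$ and $H^1(F(c_v),S)$. Pulling classes back from $U$ to $C$, we obtain the claim.

\emph{Step 3: conclusion.} Let $\Sigma\colon\bigoplus_vH^1(F(c_v),S)\to H^1(F,S)$ be the sum of the corestrictions over $w=1$ minus the sum over $w=\pi^{-1}$. This map is surjective. Applying $\rho$ to the relation in Lemma~\ref{torsor} gives $H\subset\ker\Sigma$. By Step~2 we have $H=\ker\Sigma$.

For $t\in T(L)$ there is therefore a class in $H^1(C,S)$ with value $\partial t$ over $w=1$, and with values $\partial N_{L/F}t,0,\ldots,0$ over $w=\pi^{-1}$. Lemma~\ref{torsor} gives $\cores_{L/F}[t]\equiv[N_{L/F}t]+(r-1)[1]$.
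\end{proof}

We now drop the assumption on the splitting field.

\begin{thm}\label{local}
Let $T$ be a torus over a $p$-adic field $k$. Then $\delta_{L/k}=0$ for every \'etale $k$-algebra $L$, and $\varphi\colon T(k)/R\to A_0(X)$ is an isomorphism of groups.
\end{thm}
\begin{proof}
Let $M/k$ be a finite Galois extension containing $E$ and splitting $L$. Let $\ell$ be a prime, and let $F$ be the fixed field of a Sylow $\ell$-subgroup of $\Gal(M/k)$. Then $L\otimes F$ is a product of towers of cyclic extensions of degree $\ell$. By Propositions~\ref{wild} and~\ref{tame} and formula~\eqref{trans}, the element $\delta_{L/k}(t)$ vanishes over $F$. It is thus killed by an integer prime to $\ell$, for every $\ell$. We conclude by Lemma~\ref{criterion}.
\end{proof}

\section{Tori over number fields}\label{secglobal}

Let $k$ be a number field, and put $G=\Gal(E/k)$. We write $\Sha^i$ for the subgroup of $H^i$ consisting of the classes which are trivial at all places.

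\begin{prop}\label{moving}
Let $z\in A(k)$ vanish over $k_v$ for all finite places $v$, and let $M/k$ be a finite Galois extension. Then
$$z\equiv\cores_{F_1/k}[t_1]-\cores_{F_2/k}[t_2],$$
where each $F_i$ is linearly disjoint from $M$ and $\partial t_i\in\Sha^1(F_i,S)$.
\end{prop}
\begin{proof}
Let $\Sigma$ be a non-empty finite set of finite places containing those ramified in $E$. At all other places $S$ is split by a cyclic extension. So it suffices to make the points $t_i$ $R$-trivial at the places above $\Sigma$. Fix a multiple $n\ge2$ of $|G|^2$. Represent $z$ by $z^+-z^-$, where $z^\pm\in Z(k)$ are effective and contain the point $1$.

\emph{Step 1: two cycles close to each other.} For $v\in\Sigma$, the class $z$ vanishes over a finitely generated subfield of $k_v$. By spreading out and Hensel's lemma, it vanishes over a number field $k^v\subset k_v$. By Proposition~\ref{families} there is a family $\Phi_v$ over $k^v$ with $\Phi_v(0)-\Phi_v(1)=z^+-z^-$. Write it as $\Phi^+(u)-\Phi^-(u)$ with $\Phi^\pm$ effective, and replace it by $\Phi^+(u)+\Phi^-(1-u)$. Then $\Phi_v$ is effective, so it is a morphism from a neighborhood of $\{0,1\}$ to a symmetric power of $T$. Put
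$$D=z^-+\sum_{v\in\Sigma}\cores_{k^v/k}\Phi_v(0),\qquad D_j=z^++\sum_{v\in\Sigma}\cores_{k^v/k}\Phi_v(u_{v,j}).$$
Here the sequence $u_{v,j}\in k^v$ tends to $1$ at the place given by $k^v\subset k_v$, and to $0$ at all other places of $k^v$ above $\Sigma$. Then $D_j-D\equiv z$, and $D_j$ tends to $D$ in $(\Sym^NX)(k_v)$ for every $v\in\Sigma$, where $N=\deg D$.

\emph{Step 2: separating the points.} Write $D_j$ and $D$ as push-forwards of spectra of \'etale algebras of degree $N$, the second having a factor $k$. Let $B_j$ be the product of these two algebras, and let $x_j\in X(B_j)$ be the corresponding point. There are finitely many \'etale $k_v$-algebras of a given degree, and $X$ is projective. Passing to a subsequence, we may identify all $B_j\otimes k_v$ with one algebra $B_v$, and assume that $x_j$ tends to some $x_v\in X(B_v)$. Choose generators $\lambda_j$ of $B_j$ tending to a generator $\lambda_v$ of $B_v$ for each $v\in\Sigma$.

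Put $Y=X\times\PP^1$, and let $\mathcal H$ be the Hilbert scheme of subschemes of $Y$ of length $2N$. Let $\zeta\in\mathcal H(k)$ be the divisor $2D\times\{0\}$ on the smooth curve $\operatorname{supp}(D)\times\PP^1$. The image of $(x_v,\epsilon\lambda_v)\colon\Spec B_v\to Y_{k_v}$ is a divisor on this curve, and it tends to $\zeta$ as $\epsilon\to0$. Choose $\epsilon_j\in k^\times$ tending to $0$ sufficiently slowly at all $v\in\Sigma$. Then the image $\zeta_j\in\mathcal H(k)$ of $(x_j,\epsilon_j\lambda_j)$ tends to $\zeta$ in every $\mathcal H(k_v)$, $v\in\Sigma$.

\emph{Step 3: a curve on which $z$ is locally divisible by $n$.} Fix a projective embedding of $Y$ and a large integer $q$. The tuples of $\dim Y-1$ forms of degree $q$ vanishing on a given subscheme form a vector bundle over $\mathcal H$. Let $V$ be the open subset where they cut out a smooth curve. Such a curve is geometrically connected. Since $\zeta$ has embedding dimension at most $1$, the set $V$ has a $k$-point above $\zeta$ by \cite{KA79}.

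A local section of the bundle through this point gives, for large $j$, smooth curves $C_j\supset\zeta_j$ over $k$. They tend to a smooth curve containing $\zeta$ at all $v\in\Sigma$. The two parts of $\zeta_j$ are divisors on $C_j$ which project to $D_j$ and $D$, and both tend to $D\times\{0\}$. Hence their difference $\Delta_j$ tends to zero in the relative Jacobian over $V$.

Multiplication by $n$ on this abelian scheme is \'etale, so it is open on $k_v$-points. Moreover, $C_j$ has a rational point $o$. For large $j$ the class of $\Delta=\Delta_j$ on $C=C_j$ therefore lies in $n\Pic(C_{k_v})$ for all $v\in\Sigma$. Its image in $A(k)$ is $z$.

\emph{Step 4: moving on the curve.} Let $m$ be large, and let $\Lambda$ be one of the linear systems $|\Delta+nm\,o|$ and $|nm\,o|$. For $v\in\Sigma$ it contains the divisor $nB$ of a section $s$ over $k_v$, where $B$ is reduced of degree $m$ and lies above $T$.

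As $m$ is large, we can prescribe the values on $B$ of a second section $s'$. We choose $s'$ so that at every $c\in B$ we have $s/s'=a_cy^n+\cdots$, where $y$ is a local parameter and $a_c^{-1}$ is a uniformizer of $k_v(c)$. For small $\epsilon\in k_v^\times$, the zeros of $s-\epsilon^ns'$ near $c$ form one closed point, whose residue field is totally ramified of degree $n$ over $k_v(c)$. There are finitely many such fields. So for small $\epsilon$ the image of this point in $T$ is $R$-equivalent to the image of $c$ over that residue field. It is thus $R$-trivial by Lemma~\ref{dual}b.

Consider the reduced members of $\Lambda(k_v)$ all of whose points map to $R$-trivial points of $T$. They form an open set, which we have shown to be non-empty. By Hilbert's irreducibility theorem with weak approximation \cite{Ek90}, some member of $\Lambda(k)$ lies in these open sets for all $v\in\Sigma$ and stays irreducible over $M$. The two linear systems give the two points $t_1$ and $t_2$.
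\end{proof}

\begin{prop}\label{cover}
Let $L$ be an \'etale $k$-algebra, and let $\xi\in H^1(L,S)$. There exist a flasque $k$-torus $S'$ and a homomorphism $S'\to S$ with the following properties.

a) The class $\xi$ lifts to $H^1(L,S')$.

b) For every finite extension $F/k$ linearly disjoint from $E$, the map $\Sha^1(F,S')\to\Sha^1(F,S)$ is zero.
\end{prop}
\begin{proof}
Let $\alpha_1,\ldots,\alpha_r$ be the elements of $H^2(G,\hat S)\subset H^2(k,\hat S)$ which vanish on all cyclic subgroups of $G$. By Chebotarev's theorem, every element of $\Sha^2(F,\hat S)$ is the restriction of some $\alpha_i$. By Tate duality, b) holds as soon as all the $\alpha_i$ vanish in $H^2(k,\hat S')$.

Call a finite $\Gamma_k$-set $\Omega$ \emph{covering} if every element of $\Gamma_k$ has a fixed point in it. Then the kernel $I$ of the augmentation $\Z[\Omega]\to\Z$ is flasque. Indeed, for a subgroup $H$ of a finite quotient of $\Gamma_k$ acting on $\Omega$, the group $\hat H^{-1}(H,I)$ is the quotient of $H^{\mathrm{ab}}$ by the images of the stabilizers. The lattice $I$ is the character lattice of $Q=R_{B/k}\Gm/\Gm$, where $B$ is the \'etale algebra corresponding to $\Omega$.

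Take first $\Omega=\coprod G/C$, where $C$ runs over the cyclic subgroups of $G$. Each $\alpha_i$ vanishes in $\Ext^2_{\Gamma_k}(\Z[\Omega],\hat S)$, so it is the boundary of a class in $\Ext^1_{\Gamma_k}(I,\hat S)$. These classes define an extension
\begin{equation}\label{ext}
0\to\hat S\to\hat S'\to I^r\to0.
\end{equation}
The lattice $\hat S'$ is flasque, and all the $\alpha_i$ vanish in $H^2(k,\hat S')$. Both properties persist if we pull \eqref{ext} back along a map of covering sets $\Omega'\to\Omega$.

The obstruction to lifting $\xi$ lies in $H^2(L,Q)^r$. Since $H^3(L,\Gm)=0$, it comes from classes $\beta_1,\ldots,\beta_r\in\Br(B\otimes L)$. It vanishes at the real places of $L$, because $\xi$ does. Modifying the $\beta_i$ by elements of $\Br(L)$, we may assume that they vanish at all real places of $B\otimes L$.

Let $g\in\Gamma_k$, and choose a homomorphism from $B$ to the fixed field $\bar k^g$. Each factor of $\bar k^g\otimes L$ has procyclic absolute Galois group, so it is real closed or has trivial Brauer group. Hence the $\beta_i$ vanish over $\bar k^g\otimes L$. They then vanish over $k_g\otimes L$ for some number field $k_g\subset\bar k^g$ containing the image of $B$.

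By compactness, finitely many of the open subgroups $\Gamma_{k_g}$ cover $\Gamma_k$. The product of the corresponding fields defines a covering set $\Omega'\to\Omega$. For the pullback of \eqref{ext} to $\Omega'$ the obstruction vanishes.
\end{proof}

\begin{thm}\label{global}
Let $T$ be a torus over a number field $k$. Then $\varphi\colon T(k)/R\to A_0(X)$ is an isomorphism of groups.
\end{thm}
\begin{proof}
Let $L$ be an \'etale $k$-algebra, and let $t\in T(L)$. Apply Proposition~\ref{cover} to $\xi=\partial t$. Embed $S'$ in a quasi-trivial torus $P'$, map it to $P$ through $S$, and put $T'=(P\times P')/S'$. The projection to $P$ induces a homomorphism $h\colon T'\to T$, which on $R$-equivalence classes is the map $H^1(-,S')\to H^1(-,S)$. So there is $t'\in T'(L)$ such that $h(t')$ is $R$-equivalent to $t$.

By Theorem~\ref{local}, the class $\delta_{L/k}(t')$ vanishes over $k_v$ for all finite places $v$. Proposition~\ref{moving}, applied to $T'$ with $M=E$, gives
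$$\delta_{L/k}(t')\equiv\cores_{F_1/k}[t_1]-\cores_{F_2/k}[t_2]$$
with $\partial t_i\in\Sha^1(F_i,S')$ and $[F_1:k]=[F_2:k]$. By Proposition~\ref{cover}b, the points $h(t_i)$ are $R$-trivial. Hence $\delta_{L/k}(t)=h_*\delta_{L/k}(t')=0$. We conclude by Lemma~\ref{criterion}.
\end{proof}

One may take $\hat S=\Pic(X_{\bar k})$ (see \cite{CTS77}), and then $H^1(k,\hat S)=\Br(X)/\Br(k)$. Local duality and the Poitou--Tate sequence give the following statement. Part b) is the analogue for tori of the conjecture made in \cite{CTS81} for rational surfaces.

\begin{cor}\label{conseq}
Let $X$ be a smooth projective compactification of a torus over $k$.

a) If $k$ is $p$-adic, then $A_0(X)$ is finite and dual to $\Br(X)/\Br(k)$.

b) If $k$ is a number field, then $A_0(X)$ is finite, and there is an exact sequence
$$0\to\Sha^1(k,S)\to A_0(X)\to\bigoplus_vA_0(X_{k_v})\to\operatorname{Hom}\big(\Br(X)/\Br(k),\Q/\Z\big).$$
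\end{cor}

\begin{rem}\label{example}
The theorems do not extend to all fields. Let $T_1$ be the norm one torus of the biquadratic extension of $\mathbb C((a))((b))$. Local duality holds over this field. It provides a point $t_1$ and an unramified Brauer class $\beta_1$ of order $2$ on $T_1$, with $\beta_1(1)=0$ and $\beta_1(t_1)=(a,b)$. Define $T_2$, $t_2$ and $\beta_2$ in the same way over $\mathbb C((c))((d))$, and consider $T_1\times T_2$ over $\mathbb C((a))((b))((c))((d))$. The unramified class $\beta_1\cup\beta_2$ takes the non-zero value $(a,b,c,d)$ on the cycle $\cl{(t_1,1)}\cl{(1,t_2)}$. So $\varphi$ is not a homomorphism for this torus.
\end{rem}

\end{document}
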